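\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}\newcommand{\D}{\mathbb D}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cW}{\mathcal W}\newcommand{\cZ}{\mathcal Z}
\newcommand{\sF}{\mathsf F}\newcommand{\sM}{\mathsf M}\newcommand{\oo}{\mathfrak o}
\DeclareMathOperator{\rk}{rank}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\CH}{CH}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\pf}{\noindent Proof. }

\title{The Gross-Kohnen-Zagier theorem in integral Chow groups}
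\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction.}

Borcherds [B, theorem 4.5] generalized the theorem of Gross, Kohnen and Zagier [G-K-Z] to the modular variety of any even lattice $L$ of signature $(n,2)$. He showed that the Heegner divisors are the Fourier coefficients of a modular form of weight $1+n/2$, once the divisor class group has been tensored with $\C$. We show that the tensor product can be dropped, and that this is so in every codimension. For every $g\ge1$ the series
$$\Theta_L=\sum_{T,\mu}Z(T,\mu)q^Te_\mu$$
of special cycles of codimension $g$ is a Siegel modular form of weight $1+n/2$ with coefficients in the \emph{integral} Chow group (theorem 4.5). No prime is inverted and there is no condition on $L$. The same holds on the canonical model over $\Q$, and on the regular integral models of [H-M], which are defined over $\Z$ when the discriminant is odd and squarefree (theorem 5.2). In particular the special cycles generate a finitely generated subgroup of each of these Chow groups.

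Modular forms with coefficients in an abelian group are meant in the sense of Katz [Ka]: they are sections of a vector bundle on the moduli stack of abelian varieties over $\Z$. This cannot be strengthened, because $\Theta_L$ need not be a linear combination of classical modular forms with integer coefficients. Its torsion part can be a Hasse invariant (example 6.1).

The proof goes as follows. If $L$ is large, the Heegner divisors generate a torsion free group, both on the modular variety and on its special subvarieties of small codimension. So Borcherds' theorem shows that the Fourier-Jacobi coefficients of $\Theta_L$ are Jacobi forms over $\Z$. We then need to know that a symmetric series of Jacobi forms modulo $p^r$ is a modular form. There is no notion of convergence modulo $p$, so we continue the series algebraically to a curve of supersingular abelian varieties, and from there to the whole moduli space. Finally we pass from $L\oplus A_m$ to an arbitrary $L$ by dividing by the vector valued theta function of the root lattice $A_m$, which has no zeros in any characteristic.

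The earlier results that I know of all have rational or complex coefficients. Kudla and Millson [K-M] proved modularity in cohomology. McGraw [McG] removed the Galois conjugates from Borcherds' statement. Modularity in $\CH^g\otimes\Q$ was conjectured by Kudla [Ku]. Zhang [Z] reduced it to the convergence of formal Fourier-Jacobi series, which was proved by Bruinier [Br] and Raum [R] for $g=2$ and by both [B-R] in general. Howard and Madapusi extended this to integral models, in [H-MP] for divisors and in [H-M] for all $g$. Theorem 5.2 gives the main theorem of [H-M] after tensoring with $\Q$.

Several ideas are taken from these papers and related ones. Lemma 4.3 is Zhang's argument. Enlarging the lattice and dividing by a theta function goes back to [B98, section 8] and is used for cycles in [Y-Z-Z] and [H-M]. Lemma 3.2 adapts the dimension counts of Aoki [A] and Raum [R]. The connection between formal modular forms and Lefschetz theorems is in [B-R24] and [Fa], and Flores [Fl] formulates the problem over $\Z$. Further convergence theorems over $\C$ are in [P] and [R26]. The use of Frobenius to control formal functions is as in [H-S], and the supersingular curve is the one used by Ekedahl and Oort [O] to prove connectedness theorems.

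We do not treat totally real fields, toroidal compactifications, or Green currents.

\section{Modular forms.}

This section defines modular forms with coefficients in an abelian group and records some facts about Jacobi forms. Our reference for moduli of abelian varieties is [F-C].

For $\tau$ in the Siegel half space of genus $g$ put $q_{ij}=e^{2\pi i\tau_{ij}}$ and $q^T=e^{2\pi i\tr T\tau}$. Let $\cA_g$ be the stack over $\Z$ of principally polarized abelian varieties, with Hodge line bundle $\omega$. Mumford's construction gives a point of $\cA_g$, with a trivialization of $\omega$, over
$$R=\Z[q_{ij}^{\pm1}:i<j][[q_{11},\dots,q_{gg}]][(q_{11}\cdots q_{gg})^{-1}].$$
The fibers of $\cA_g$ are smooth and geometrically irreducible, and $\Spec R$ dominates each of them. So if $\cE$ is a vector bundle and $A$ is an abelian group, a section of $\cE\otimes A$ is determined by its expansion over $R$. Applying this to quotients gives the $q$-expansion principle in the following form, which also holds with level structure.

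\begin{itemize}
\item[(2.1)] Let $\cE$ be a subbundle of $\cE'$ and $A$ a subgroup of $A'$. A section of $\cE'\otimes A'$ whose expansion takes values in $\cE$ and has coefficients in $A$ is a section of $\cE\otimes A$.
\end{itemize}

For an even lattice $L$ we write $D_L=L'/L$, and for $x\in(L\otimes\Q)^g$ we write $Q(x)$ for the matrix $((x_i,x_j)/2)$. A half integral matrix $S\ge0$ of size $m$ gives a line bundle
$$\cP_S=\bigotimes_i\cP_{ii}^{s_{ii}}\otimes\bigotimes_{i<j}\cP_{ij}^{2s_{ij}}$$
on the $m$-th power of the universal abelian scheme, where $\cP_{ij}$ is the Poincar\'e bundle on the coordinates $i$ and $j$. Its direct image on $\cA_g$ is a vector bundle and commutes with base change. If $2S$ is the Gram matrix of a positive definite lattice $K$, then over $R$ this direct image is free on the theta functions $\theta_{K,\mu}(\tau,z)$ for $\mu\in D_K^g$, divided by $q^{Q(\mu)}$. Let $\cE_K$ be the dual bundle. We write the expansion of a section $\Psi$ of $\cE_K$ as $\sum_\mu\Psi(\theta_{K,\mu})e_\mu$. Evaluation at the origin is a section $\theta_K$ of $\cE_K$, with expansion $\sum_{y\in K'^g}q^{Q(y)}e_y$.

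Now let $L$ have signature $(n,2)$. (It is the lattice $M$ of [B] with the sign changed.) By [N] there is a positive definite $K$ with the same discriminant form, and $\rk K\equiv n-2\bmod8$. Put
$$\cE_L=\cE_K\otimes\omega^{(\rk L-\rk K)/2}.$$
The exponent is even. Over $\C$ the sections of $\cE_L$ are the modular forms of weight $1+n/2$ for the Weil representation $\rho_L$ of $Mp_{2g}(\Z)$ on $\C[D_L^g]$. The bundles given by two choices of $K$ are isomorphic over $\C$ by a map preserving expansions, and by (2.1) this map and its inverse are defined over $\Z$. So $\cE_L$ does not depend on $K$. For any positive definite $K_0$ we have $\cE_{L\oplus K_0}=\cE_L\otimes\cE_{K_0}$.

We define a \emph{modular form of weight $1+n/2$ and type $\rho_L$ with coefficients in $A$} to be a section of $\cE_L\otimes A$ whose expansion involves only $T\ge0$. The coefficients of such a form lie in a finitely generated subgroup of $A$. For $A\subseteq\C$ we get the classical forms with Fourier coefficients in $A$.

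\begin{lemma}
If $K$ is the root lattice $A_m$ then $\theta_K$ spans a subbundle of $\cE_K$.
\end{lemma}

\pf We have to show that the origin is not a base point of $\cP_S$, for any principally polarized abelian variety $B$ over an algebraically closed field. Identify $B\otimes K$ with the subvariety $\sum b_i=0$ of $B^{m+1}$. By the theorem of the cube, $\cP_S$ is the restriction of $\cO(\vartheta)^{\boxtimes(m+1)}$ for any translate $\vartheta$ of the theta divisor. Choosing $\vartheta$ not to contain $0$ proves lemma 2.1.

\medskip
The \emph{index} of a matrix $T$ is the block obtained by deleting its first row and column. The \emph{$S$-part} of a series is the sum of its terms of index $S$. Embed $SL_2$ in $Sp_{2g}$ using the first coordinate. Let $P_1$ be the standard parabolic subgroup with Levi factor $SL_2\times GL_{g-1}$, and let $\Gamma^J$ be generated by $SL_2(\Z)$ and the integral points of the unipotent radical of $P_1$. As usual we regard a Jacobi form $\phi(\tau_{11},z)$ of index $S$ as a function on the Siegel half space, all of whose terms have index $S$.

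Let $J_S(L)$ be the group of such holomorphic functions with values in $\C[D_L^g]$ that transform with weight $1+n/2$ and type $\rho_L$ under the inverse image of $\Gamma^J$, and have integer coefficients supported on $T\ge0$. For $g=1$ these are just modular forms. The group $J_S(L)$ is finitely generated and is saturated in the group of all integral series, so the coefficient functionals generate its dual. Hence
\begin{itemize}
\item[(2.2)] an element of $J_S(L)\otimes A'$ with coefficients in a subgroup $A$ lies in $J_S(L)\otimes A$.
\end{itemize}

Given a prime $p$, let $O\subset\C$ be the ring generated by the roots of unity of order prime to $p$, localized at a prime above $p$. It is a discrete valuation ring with uniformizer $p$. Its residue field $\F$ is an algebraic closure of $\Z/p$.

\begin{lemma}
There is a constant $c$, depending only on $L$, such that for $S>0$ every coefficient functional on $J_S(L)$ is an integral linear combination of those with $\det T\le c\det S$.
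\end{lemma}

\pf It is enough to show that an element which is nonzero modulo a prime $p$ has a coefficient prime to $p$ in this range. Fix $\mu_2,\dots,\mu_g$ so that its components $\phi_{\mu_1}$ are not all zero modulo $p$. Choose a positive definite $K$ whose discriminant form is minus that of $L$, and let $m$ be the level of $L$. Then
$$\psi(\tau,z,w)=\sum_{\mu_1}\phi_{\mu_1}(\tau,mz)\theta_{K,\mu_1}(\tau,w)$$
is a scalar Jacobi form for $SL_2(\Z)$ of weight $k=(\rk L+\rk K)/2$ and some half integral index $S_1$, and it is nonzero modulo $p$. For vectors $\alpha,\beta$ over $\Z_{(p)}$ the functions $\psi_{\alpha,\beta}=q^{\alpha^tS_1\alpha}\psi(\tau,\alpha\tau+\beta)$ are modular forms over $O$ of level prime to $p$. They are permuted by $SL_2(\Z)$ up to roots of unity.

Some $\psi_{0,\beta}$ is nonzero modulo $p$, and then so are all its translates under $SL_2(\Z)$. Their product over a set of coset representatives has level 1, so one of them has order at most $k/12$ modulo $p$. The coefficient at $T$ only contributes to exponents at least $\min v^tTv=\det T/\det S$, the minimum being over real vectors with $v_1=1$. This proves lemma 2.2, with $c=k/12$.

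\medskip
We also need scalar Jacobi forms with level. Let $J_{k,S}$ be the $O$-module of Jacobi forms of weight $k\in\Z$ and index $S$ for the groups $\Gamma^J\cap\Gamma(N)$ with $p\nmid N$, with poles allowed at the cusps and with coefficients in $O$. After replacing $z$ by $Nz$ these are the sections of $\omega^k\otimes\cP_{N^2S}$ on a power of the universal elliptic curve over the open modular curve of level $N$. This curve is affine, so $J_{k,S}/p^r$ consists of all such sections over $O/p^r$, and it embeds in the series over $O/p^r$. The sum of the $J_{k,S}$ over $S$ is stable under $SL_2(\Z)$ by the $q$-expansion principle. It is visibly stable under the elements of $P_1(\Z_{(p)})$ in the Siegel parabolic subgroup, and so it is stable under all of $P_1(\Z_{(p)})$.

\section{Series of Jacobi forms.}

The aim of this section is theorem 3.7, which recognizes a modular form with coefficients in an abelian group from its $S$-parts. Most of the work is for scalar forms modulo $p$. Until theorem 3.7 we take $g\ge2$, and all levels $N\ge3$ are prime to $p$.

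Put $G=Sp_{2g}(\Z_{(p)})$, and let $P$ be its Siegel parabolic subgroup. The weight $k$ slash action of $P$ makes sense on series $\sum_{T\ge0}c(T)q^T$ over $O/p^r$ in which the exponents of the $q_{ij}$ have bounded denominators prime to $p$. A \emph{formal form} of weight $k$ and level $N$ is a family $f=(f_\gamma)_{\gamma\in G}$ of such series with the following properties.
\begin{itemize}
\item[(a)] $f_{\delta\gamma}=f_\gamma$ for $\delta\in\Gamma(N)$, and $f_{\gamma\pi}=f_\gamma|\pi$ for $\pi\in P$.
\item[(b)] Each $S$-part of $f_\gamma$ lies in $J_{k,S}/p^r$, and $f_{\gamma s}=f_\gamma|s$ for $s\in SL_2(\Z)$.
\end{itemize}
It is enough to give the $f_\gamma$, and to check (a) and (b), within $Sp_{2g}(\Z)$. Indeed $G=Sp_{2g}(\Z)(P\cap P_1)$, so (a) extends the family uniquely. For $\pi\in P\cap P_1$ we can write $\pi s=s'\pi'$ with $s'\in SL_2(\Z)$ and $\pi'\in P\cap P_1$, and this gives (b).

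Let $X_g(N)$ be the moduli scheme over $O$ with symplectic level $N$ structure. A classical form $h$ over $O$ gives the formal form $(h|\gamma)$. If $h$ is a cusp form then the set $h\ne0$ is affine, and these sets cover $X_g(N)$. So any section of $\omega^k$ modulo $p^r$ on this set lifts to a classical form after multiplication by a power of $h$.

As $P$ and $SL_2(\Z)$ generate $G$, a formal form is determined by $f_1$. It follows, on multiplying by a power of a cusp form, that if $f_1$ is the expansion of a section $\varphi$ of $\omega^k$ then $f_\gamma$ is the expansion of $\varphi|\gamma$.

\begin{theorem}
If $f$ is a formal form of weight $k$ and level $N$ over $O/p^r$, then $f_1$ is the expansion of a section of $\omega^k$ on $X_g(N)\otimes O/p^r$.
\end{theorem}

Until the last step of the proof we take $r=1$ and work over $\F$. Put $X=X_g(N)_\F$ and $d=\dim X$. The formal forms of all levels make a graded integral domain $\sF$, containing the ring $\sM$ of reductions of classical forms. We write $\sF(N)$ and $\sM(N)$ for the parts of level $N$. The action $(f|\delta)_\gamma=f_{\delta\gamma}$ of $G$ on $\sF$ extends by strong approximation to the group $\hat G$ of points of $Sp_{2g}$ over the finite adeles prime to $p$.

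The group $\hat G$ also acts on the tower $\tilde X_g=\varprojlim X_g(N)_\F$. Its orbits are the classes for prime to $p$ quasi-isogenies preserving polarizations, and the stabilizer of a point is its group of such self quasi-isogenies.

\begin{lemma}
Theorem 3.1 holds for $g=2$ and $r=1$.
\end{lemma}

\pf Let $\sF^0$ and $\sM^0$ be the even weight parts of the rings of $Sp_4(\Z)$-invariants. Let $V_k$ be the space of level 1 elliptic modular forms of weight $k$ over $\F$; its dimension is at most $k/12+1$.

A nonzero $f\in\sF^0_k$ is unchanged by inverting $q_{12}$, so we can expand it in powers of $t=q_{12}-2+q_{12}^{-1}$. Let $t^ju(q_{11},q_{22})$ be the leading term. The coefficient of $q_{22}^m$ in $u$ is the Taylor coefficient of order $2j$ of an $SL_2(\Z)$-invariant Jacobi form of index $m$ whose lower Taylor coefficients vanish. So it lies in $V_{k+2j}$. It is zero if $m<j$, because the Jacobi form is a theta function of degree $2m$ on the Tate curve. As $u$ is symmetric, the leading term is $\chi^j$ times a symmetric element of $V_{k-10j}\otimes V_{k-10j}$, where $\chi=t\Delta(q_{11})\Delta(q_{22})$. Hence
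$$\dim\sF^0_k\le\sum_{j\le k/10}\frac{(k-10j)^2}{288}+O(k^2)=\frac{k^3}{8640}+O(k^2).$$
By Igusa's results [I] the right side is also $\dim\sM^0_k$, and $\chi$ is the leading term of the integral cusp form $\chi_{10}$.

Some power of $\omega$ is generated by integral modular forms on the minimal compactification of $\cA_2$. So $\bigoplus_kV_k\otimes V_k$ is finite over a finitely generated ring of restrictions of elements of $\sM^0$. The ring of leading terms of $\sF^0$ is therefore finite over that of $\sM^0$, and $\sF^0$ is a finite $\sM^0$-module. The dimension count shows that it has rank 1.

Let $\mathcal K$ be the field of ratios of elements of $\sF(N)$ of equal weight. The group $Sp_4(\Z/N)/\pm1$ acts on $\mathcal K$, and acts faithfully on the subfield $\F(X)$. Its fixed field consists of ratios of elements of $\sF^0$, so lies in $\F(X)$. By Galois theory $\mathcal K=\F(X)$. So every homogeneous $f\in\sF(N)$ is a rational section of a power of $\omega$. It is integral over $\sF^0$, hence over $\sM^0$, and $X$ is normal, so it has no poles. This proves lemma 3.2.

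\medskip
From now on let $g\ge3$. Let $\cF$ be the quasi-coherent $\cO_X$-algebra whose sections on the set $h\ne0$, for a cusp form $h\in\sM(N)$, are the elements of weight 0 in $\sF(N)[1/h]$.

\begin{lemma}
If $u_1,\dots,u_d$ are \'etale coordinates on such an open set $U$, then every $f\in\cF(U)$ is uniquely of the form $\sum_\alpha u^\alpha f_\alpha^p$, with $0\le\alpha_i<p$ and $f_\alpha\in\cF(U)$.
\end{lemma}

\pf We first show that the operator
$$C\Big(\sum c(T)q^T\Big)=\sum c(pT)^{1/p}q^T,$$
applied to each $f_\gamma$, takes formal forms of weight $g+1+pj$ to formal forms of weight $g+1+j$. It commutes with $P$, because the two weights are congruent modulo $p-1$ and $p$-th roots in $\F$ are unique. On the $(g-1)$-st power of the universal elliptic curve the canonical bundle is $\omega^{g+1}$. So the Cartier operator takes sections of
$$\omega^{g+1+pj}\otimes\cP_{pN^2S}=\omega^{g+1}\otimes(\omega^j\otimes\cP_{N^2S})^p$$
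to sections of $\omega^{g+1+j}\otimes\cP_{N^2S}$. It commutes with $SL_2(\Z)$, and on expansions it is $C$. This gives (b).

The ring $\cF(U)$ lies in the fraction field of the level $N$ version of $R$ over $\F$. This field has the $q_{ij}^{1/N}$ as a $p$-basis. The Kodaira-Spencer isomorphism shows that the $u_i$ are also a $p$-basis, and that $du_1\wedge\dots\wedge du_d=w\bigwedge d\log q_{ij}$, where $w$ is the expansion of a generator of $\omega^{g+1}$ on $U$. So the $f_\alpha$ exist uniquely in this field. Computing the Cartier operator in both $p$-bases gives
$$f_\alpha=w^{-1}C\Big(wf\prod_iu_i^{p-1-\alpha_i}\Big).$$
The argument of $C$ has weight $g+1$ and can be written as $f'/h^{pm}$ with $f'\in\sF(N)$. Then $f_\alpha=C(f')/wh^m$ lies in $\cF(U)$. This proves lemma 3.3.

\medskip
In other words $\cF$ is its own pullback under Frobenius. In particular $\cF=\cO_X\cdot\cF^{p^e}$ for every $e$. We use two consequences for homomorphisms of $\cO_X$-algebras.
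\begin{itemize}
\item[(3.1)] If $Y$ is an irreducible variety over $X$, two homomorphisms $\cF\to\cO_Y$ that agree at one closed point are equal. (They agree modulo every power of its maximal ideal.)
\item[(3.2)] A homomorphism $\cF\to\cO_X/I$ lifts uniquely to the $I$-adic completion. (Pull it back by powers of Frobenius.)
\end{itemize}

Fix a supersingular elliptic curve $E$ and a point $x_1$ of $\tilde X_1$ above it. Put $x=(x_1,\dots,x_1)\in\tilde X_g$. The ring $\oo=\mathrm{End}(E)\otimes\Z_{(p)}$ is local, with residue field of order $p^2$. Every positive unit of $\Z_{(p)}$ is the norm of a unit of $\oo$, by the Hasse-Schilling theorem. The stabilizer of $x$ in $\hat G$ is the unitary group $U_g(\oo)$ of the form $\sum\bar v_iv_i$.

We recall from [O] that the Ekedahl-Oort strata of $X$, on which the $p$-kernel is geometrically constant, are smooth. The only stratum of dimension 0 is the set of superspecial points, and the only one of dimension 1 has elementary sequence $(0,\dots,0,1)$. Let $W$ be the union of these two. Let $X^*$ be the normalization of the minimal compactification of $X$.

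\begin{lemma}
The set $W$ is the common zero set in $X^*$ of $d-1$ sections of positive powers of $\omega$. Its components are complete curves, each containing a superspecial point. The points of $\tilde X_g$ above $W$ are the points $\gamma(b,x_1,\dots,x_1)$ with $\gamma\in\hat G$ and $b\in\tilde X_2$ supersingular. In any genus at least 2 the superspecial points of the tower form one orbit.
\end{lemma}

\pf Boxer [Bo, sections 1.4--1.6] shows that on the union of the closures of the $i$-dimensional strata in the minimal compactification there is a section of a positive power of $\omega$ whose zero set is the corresponding union for $i-1$; see also [G-K]. As $\omega$ is ample, powers of these sections extend to the whole compactification. The set $W$ has $p$-rank 0, so its closure misses the boundary. This gives the first two statements.

Let $\mathbf D$ be the contravariant Dieudonn\'e module of a point $A$ of the 1-dimensional stratum, and let $N_i$ be a final filtration of $N_{2g}=\mathbf D/p$. The elementary sequence gives
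$$VN_{2g}=N_g,\qquad VN_g=N_1,\qquad F^{-1}N_1=N_{g+1},\qquad F^{-1}N_{g+1}=N_{2g}.$$
So $A$ has $a$-number $g-1$, and $F^2N_{2g}=N_1=V^2N_{2g}$. It follows that $\mathbf D_1=F^{-1}(F\mathbf D+V\mathbf D)$ contains $\mathbf D$ with colength 1 and satisfies $F\mathbf D_1=V\mathbf D_1$. Thus there is an isogeny of degree $p$ onto $A$ from a superspecial abelian variety, which is isomorphic to $E^g$.

The induced polarization of $E^g$ has degree $p^2$. It is a positive definite hermitian form over $\oo$ whose reduction has corank at most 2. A nonzero hermitian form over the residue field has a vector of nonzero length, so we can split off $g-2$ orthonormal vectors. The kernel of the isogeny lies in the remaining factor $E^2$. Hence $A$ is in the orbit of $B\times E^{g-2}$ for a supersingular principally polarized surface $B$. Conversely all such products lie in $W$, because the supersingular $B$ that are not superspecial all have the same $p$-kernel. For a superspecial point the same splitting argument gives an orthonormal basis. This proves lemma 3.4.

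\begin{lemma}
Every section of $\omega^k$ on the formal completion of $X$ along $W$ comes from a unique section on $X$.
\end{lemma}

\pf Adding two more sections to powers of those in lemma 3.4 gives a finite map $X^*\to\mathbf P^d$ for which $W$ is the inverse image of a line. The direct image of $\omega^k$ from $X$ to $\mathbf P^d$ is reflexive, so it is the kernel of a map between sums of line bundles $\cO(a)$. Completion is exact, so it is enough to prove the statement for $\cO(a)$ along a line. A formal section of $\cO(a)$ is a power series $\sum c_\alpha y^\alpha$ in the equations $y_i$ of the line, with $c_\alpha\in H^0(\mathbf P^1,\cO(a-|\alpha|))$, and is therefore a polynomial. This proves lemma 3.5.

\begin{lemma}
The group $U_g(\oo)$ is generated by the subgroups $\prod_iU(V_i\otimes\oo)$, where $\Z_{(p)}^g=\bigoplus V_i$ runs over the orthogonal decompositions with ranks $2,1,\dots,1$.
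\end{lemma}

\pf By induction it is enough to move any unit vector $v$ to a basis vector, using only the coordinates on which $v$ is supported. Put $n_i=\bar v_iv_i$. Suppose $v_i,v_j\ne0$ with $i\ne j$, and $n_i+n_j$ is a unit. Then $(v_i,v_j)$ is a multiple of a unit vector of $\oo^2$, which extends to an orthonormal basis. So an element of $U_2(\oo)$ makes $v_j=0$.

If the support has more than one element and there is no such pair, then, as $\sum n_i=1$, we must have $p=2$, and the nonzero $v_i$ are units and at least three in number. Say $v_1,v_2,v_3$ are among them. Let $c\in\oo$ have order 3. Multiplying coordinates by powers of $c$, we can assume $(v_1,v_2,v_3)\equiv(c,1,1)$ in the residue field. Now $\Z_{(2)}^3$ is the sum of $\langle(1,1,1)\rangle$ and its orthogonal complement. Multiplication by $c$ on the first summand adds $(c-1)(v_1+v_2+v_3)/3\equiv1$ to each of the three coordinates. Afterwards $v_1$ is a unit and $v_2$ is not, so either $v_2=0$ or the first case applies. This proves lemma 3.6.

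\medskip
\noindent Proof of theorem 3.1.

\emph{Step 1: restriction to products.} Put $Y=\tilde X_2\times\tilde X_1^{g-2}$, and let $H\subset\hat G$ be the adelic points of $Sp_4\times SL_2^{g-2}$. In $f\in\sF$ set $q_{ij}$ and its roots equal to 1 for all $i<j$ except $(1,2)$. As a series in $q_{11},q_{12},q_{22}$, each coefficient of the result is a formal form of genus 2, hence a modular form by lemma 3.2. As a series in $q_{ii}$ for $i\ge3$, each coefficient is an elliptic modular form, by (b) and a permutation in $P$. These spaces of forms are finite dimensional, so the restricted series lies in their tensor product. We get a ring homomorphism
$$\rho:\sF\longrightarrow\bigoplus_kH^0(Y,\omega^k)$$
extending restriction on $\sM$. It commutes with each factor of $H$, by (a), (b) and the remark before theorem 3.1.

\emph{Step 2: superspecial points.} By an \emph{evaluation} at $y\in\tilde X_g(\F)$ we mean a graded ring homomorphism $\sF\to\bigoplus\omega_y^k$ extending the usual one on $\sM$. An element $\gamma\in\hat G$ carries evaluations at $y$ to evaluations at $\gamma y$. For $y\in Y$ the map $\rho$ gives an evaluation $e_y$, and $he_y=e_{hy}$ for $h\in H$. We claim that $U_g(\oo)$ fixes $e_x$.

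Take a decomposition as in lemma 3.6, and let the columns of $a\in GL_g(\Z_{(p)})$ be a basis adapted to it. Then $S=(a^ta)^{-1}$ is block diagonal. The element $m\in P$ acting by $\tau\mapsto a\tau a^t$ takes the curve $\tau_{11}S$ to the curve $\tau_{11}1_g$. So the diagonal map $\delta:\tilde X_1\to\tilde X_g$ factors as $m\delta'$. Here $\delta'$ sends an elliptic curve to its $g$-th power with a block diagonal polarization and level structure, so it takes values in $Y$. The forms $\delta^*\rho(f)$ and $\delta'^*\rho(f|m)$ are equal, since both have the expansion $\sum c(T)q^{\tr T}$ when $f_1=\sum c(T)q^T$. Therefore $e_x=me_y$ with $y=\delta'(x_1)$. Hence $e_x$ is fixed by the stabilizer of $x$ in $mHm^{-1}$, which is $\prod U(V_i\otimes\oo)$. The claim follows from lemma 3.6.

So each superspecial point $\gamma x$ has a well defined evaluation $\gamma e_x$, which we call canonical. If $y=(b,x_1,\dots,x_1)$ is superspecial then $y\in Hx$, so $e_y$ is canonical. On $\sF(N)$ the canonical evaluation depends only on the image of the point in $X$.

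\emph{Step 3: the curve $W$.} Take $\gamma\in\hat G$, and let $B$ be the normalization of a component of the supersingular locus in genus 2 at a sufficiently high level. The map $b\mapsto\gamma(b,x_1,\dots,x_1)$ is a finite map from the complete curve $B$ to $W$, and $f\mapsto\rho(f|\gamma)$ gives a homomorphism $\cF\to\cO_B$. By lemma 3.4 finitely many of these curves cover $W$. Their disjoint union gives a finite surjection $\nu:W'\to W$ and a homomorphism $s:\cF\to\nu_*\cO_{W'}$.

We claim that $s$ takes the same value at any two points $b\in B$ and $b'\in B'$ with the same image in $W$. If this image is superspecial, the claim is step 2. Otherwise it is a smooth point of $W$, lying on a single component, with normalization $B_0$ say. A component of $B\times_{B_0}B'$ through $(b,b')$ maps onto $B_0$, so it contains a point above a superspecial point. The two pullbacks of $s$ agree there, hence at $(b,b')$ by (3.1).

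The algebra $\mathcal B\subseteq\nu_*\cO_{W'}$ of functions constant on the fibers of $\nu$ has spectrum finite and bijective over $W$. So $\mathcal B^{p^e}\subseteq\cO_W$ for some $e$. As $\cF=\cO_X\cdot\cF^{p^e}$, the map $s$ takes values in $\cO_W$.

\emph{Step 4: extension to $X$.} By (3.2) and lemma 3.5, $s$ extends to an $\sM(N)$-algebra homomorphism $\sigma:\sF(N)\to\bigoplus H^0(X,\omega^k)$. Let $\pi\in P$ be a translation. The homomorphisms $f\mapsto\rho(f|\pi)$ and $f\mapsto(\sigma(f)|\pi)|_Y$ agree at $x$, where both are given by the canonical evaluation at $\pi x$. They are therefore equal, by (3.1) at a finite level. So $f_1$ and the expansion of $\sigma(f)$ agree whenever the variables eliminated in step 1 are replaced by roots of unity. The coefficient of each monomial in the $q_{ii}$ is a Laurent polynomial in the other variables, so the two series are equal. This settles the case $r=1$.

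\emph{Step 5: higher powers of $p$.} Let $f$ be a formal form over $O/p^r$, with $g\ge2$, and let $h$ be a cusp form over $O$ that is nonzero modulo $p$. By the case $r=1$ there are $m$ and a classical form $h'$ with $h^mf-h'=pf'$. Then $f'$ is a formal form over $O/p^{r-1}$, so by induction on $r$ it is a section of a power of $\omega$. Thus $f_1$ is the expansion of a section on the set $h\ne0$. These sections glue by the $q$-expansion principle. This proves theorem 3.1.

\medskip
Now let $g\ge1$. We call a series $\Psi=\sum_{T\ge0,\,\mu\in D_L^g}c(T,\mu)q^Te_\mu$ with coefficients in an abelian group $A$ \emph{admissible} if
\begin{itemize}
\item[(i)] $c(T,\mu)=0$ unless $T-Q(\mu)$ is half integral, and $c(a^tTa,\mu a)=c(T,\mu)$ for all $a\in GL_g(\Z)$;
\item[(ii)] for each $S$, the $S$-part of $\Psi$ lies in $J_S(L)\otimes A$.
\end{itemize}
Condition (i) is the transformation law for the Siegel parabolic subgroup.

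\begin{theorem}
An admissible series with coefficients in a finitely generated abelian group $A$ is a modular form of weight $1+n/2$ and type $\rho_L$ with coefficients in $A$.
\end{theorem}

\pf For $g=1$ this is (ii), so let $g\ge2$. We can assume that $A$ is $\Z$ or $\Z/p^r$. Bruinier and Raum [B-R] prove that a complex series satisfying (i) whose $S$-parts are Jacobi forms is a Siegel modular form. With (2.1) this settles $A=\Z$.

Let $A=\Z/p^r$. For large $j$ the bundle $\cE_L^\vee\otimes\omega^j$ on $X_g(N)$ is generated by global sections, and by the Koecher principle their expansions involve only $T\ge0$. If $s$ is such a section, the series $\langle s|\gamma,\Psi\rangle$ for $\gamma\in Sp_{2g}(\Z)$ make a formal form of weight $j$. Indeed (a) follows from (i). Condition (b) follows from (ii), because each $S$-part is a finite $A$-linear combination of pairings of parts of $s|\gamma$ with elements of the groups $J_{S'}(L)$.

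By theorem 3.1 each $\langle s,\Psi\rangle$ is a section of $\omega^j$ modulo $p^r$. A generating set of sections $s$ embeds $\cE_L$ as a subbundle of a sum of copies of $\omega^j$. So by (2.1), $\Psi$ is a section of $\cE_L$ on $X_g(N)\otimes O/p^r$. We also have $\langle s,\Psi\rangle|\gamma=\langle s|\gamma,\Psi\rangle$ for all $s$, so this section is invariant under $Sp_{2g}(\Z)$ and descends to $\cA_g$. Its coefficients lie in $\Z/p^r$, and another use of (2.1) proves theorem 3.7.

\section{Special cycles as Fourier coefficients.}

Here we prove the main theorem over $\C$, by checking the hypotheses of theorem 3.7 for large lattices and then restricting to arbitrary ones.

Let $L$ be an even lattice of signature $(n,2)$. Let $\D$ be one component of the space of isotropic lines $\C z\subset L\otimes\C$ with $(z,\bar z)<0$. Let $\Gamma_L$ be the group of automorphisms of $L$ that preserve $\D$ and act trivially on $D_L$. The orbifold $X_L=[\Gamma_L\backslash\D]$ is the quotient stack of a smooth quasi-projective variety by a finite group. We write $\CH^*(X_L)$ for its integral Chow ring [E-G], so that $\CH^1(X_L)=\Pic(X_L)$. Let $\cL$ be the tautological line bundle and $\lambda$ its class.

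If $U\subset L\otimes\Q$ is a positive definite subspace, put $L_U=L\cap U^\perp$. The projection $L'\to L_U'$ is onto, so the pointwise stabilizer of $U$ in $\Gamma_L$ is $\Gamma_{L_U}$. There is a finite unramified map $i_U:X_{L_U}\to X_L$, with conormal bundle $U\otimes\cL$. For $x\in L'^g$ spanning $U$ put
$$Z(x)=(-\lambda)^{g-\dim U}i_{U*}(1)\in\CH^g(X_L),$$
and put $Z(x)=0$ if the span of $x$ is not positive definite. Kudla's class $Z(T,\mu)$ is the sum of $Z(x)$ over the $\Gamma_L$-orbits of $x\in\mu+L^g$ with $Q(x)=T$. For $g=1$ these are the Heegner divisors, together with the constant term $Z(0,0)=-\lambda$. We let $\Theta_L=\sum Z(T,\mu)q^Te_\mu$.

\begin{lemma}
If $K$ is positive definite and $j:X_L\to X_{L\oplus K}$ is the natural map, then $j^*\Theta_{L\oplus K}=\Theta_L\otimes\theta_K$.
\end{lemma}

\pf Consider the special cycle of $X_{L\oplus K}$ with matrix $T$ and coset $(\mu,\nu)$. Its fiber product with $X_L$ is the disjoint union of the $X_{L_U}$, taken over the $\Gamma_L$-orbits of pairs $(x,y)$ in this coset with $Q(x)+Q(y)=T$ for which the span $U$ of $x$ is positive definite. If $U_1$ is the span of $(x,y)$, the excess bundle is dual to $\ker(U_1\to U)\otimes\cL$. Its top Chern class is $(-\lambda)^{\dim U_1-\dim U}$. So by the excess intersection formula [Fu, 6.3 and 6.6] the pair $(x,y)$ contributes $Z(x)$. This proves lemma 4.1.

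\medskip
Let $e(L)$ be the minimum over all primes $p$ of the rank of the bilinear form on $L/pL$. It is $\rk L$ minus the least number of generators of $D_L$. We have $e(L_U)\ge e(L)-2\dim U$ and $e(L\oplus A_m)\ge m-1$.

\begin{lemma}
If $g=1$ and $e(L)\ge6$, then the coefficients of $\Theta_L$ generate a torsion free group $A$, and $\Theta_L$ is an $A$-linear combination of classical modular forms with integer coefficients.
\end{lemma}

\pf By [N, 1.13.5] the lattice $L$ splits off two hyperbolic planes. For such a lattice, with rank at least 6 modulo 2 and at least 5 modulo 3, the only characters of $\Gamma_L$ are $1$ and $\det$ [G-H-S, theorem 1.7]. As $\D$ is simply connected, every torsion line bundle on $X_L$ comes from a character.

Let $\sigma\in\Gamma_L$ be the reflection in a vector $v\in L$ with $Q(v)=1$. Its action on the fiber at a general point of $v^\perp$ gives a homomorphism $\Pic(X_L)\to\{\pm1\}$. This is nontrivial on the bundle of $\det$, and trivial on $\cL$. On a divisor it is given by the parity of the multiplicity of $v^\perp$. If $x\in\mu+L$ is a multiple of $v$ then $-x=\sigma x$ also lies in $\mu+L$, so this multiplicity is even for every Heegner divisor. So the homomorphism is trivial on $A$, and $A$ is torsion free.

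By [B, theorem 4.5] and [McG], the image of $\Theta_L$ in the series over $\Pic(X_L)\otimes\Q$ is a linear combination of modular forms with integer coefficients. As $A$ embeds in this group, (2.2) proves lemma 4.2.

\begin{lemma}
If $e(L)\ge2g+4$ then $\Theta_L$ is admissible.
\end{lemma}

\pf Condition (i) is clear from the definition. For (ii), fix $x_2,\dots,x_g$ with matrix $S$ and positive definite span $U$; there are finitely many orbits of such tuples. Write $x_1=u+v$ with $u\in U$ and $v\in L_U'$. Then $Z(x)=(-\lambda)^{g-1-\dim U}i_{U*}Z(v)$, where $Z(v)$ is formed on $X_{L_U}$. So the contribution of this orbit to the $S$-part of $\Theta_L$ is the image under $(-\lambda)^{g-1-\dim U}i_{U*}$ of
$$\sum_{x_1\in L'/L_U}\Phi_v(\tau_{11})\,q^{Q(u,x_2,\dots,x_g)}e_{(x_1,\dots,x_g)},\eqno(4.1)$$
where $\Phi=\sum\Phi_ve_v$ is the genus 1 series of $L_U$.

If $\Phi$ is replaced by a classical modular form of the same weight and type with integer coefficients, then (4.1) lies in $J_S(L)$. Indeed it is the product of $\Phi$ with the Jacobi theta function of $L\cap U$, followed by the usual map from the Weil representation of $(L\cap U)\oplus L_U$ to that of $L$. As $e(L_U)\ge6$, lemma 4.2 now shows that (4.1) lies in $J_S(L)\otimes\Pic(X_{L_U})$. This proves lemma 4.3.

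\begin{lemma}
If $e(L)\ge2g+4$ then the $Z(T,\mu)$ generate a finitely generated group.
\end{lemma}

\pf We use induction on $g$; for $g=1$ the statement follows from (ii). If $T$ is singular we can assume by (i) that its first row is zero. Then $Z(T,\mu)$ is 0 or is $-\lambda$ times a special cycle of codimension $g-1$. So these classes generate a finitely generated group.

Let $T>0$, and let $c$ be as in lemma 2.2. If $\det T$ is large enough, Minkowski's theorem shows that $T^{-1}$ takes a value less than $1/c$ on some primitive vector. After a change of basis this says $c\det S<\det T$, where $S$ is the index of $T$. By (ii) and lemma 2.2, $Z(T,\mu)$ is then an integral combination of classes with smaller determinant. The matrices $T$ have bounded denominators, and those with bounded positive determinant fall into finitely many orbits under $GL_g(\Z)$. This proves lemma 4.4.

\begin{theorem}
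Let $L$ be any even lattice of signature $(n,2)$, and let $g\ge1$. Then
$$\Theta_L=\sum_{T\ge0}\sum_{\mu\in D_L^g}Z(T,\mu)q^Te_\mu$$
is a Siegel modular form of genus $g$, weight $1+n/2$ and type $\rho_L$ with coefficients in the integral Chow group $\CH^g(X_L)$. In particular its coefficients generate a finitely generated group.
\end{theorem}

\pf Let $K=A_m$ with $m\ge2g+5$. By lemmas 4.3 and 4.4 and theorem 3.7, $\Theta_{L\oplus K}$ is a modular form. So by lemma 4.1, $\Theta_L\otimes\theta_K$ is the expansion of a section of $\cE_L\otimes\cE_K\otimes\CH^g(X_L)$. By lemma 2.1, tensoring with $\theta_K$ embeds $\cE_L$ as a subbundle of $\cE_L\otimes\cE_K$. Theorem 4.5 now follows from (2.1).

\medskip
By pulling back, the theorem also holds for any subgroup of finite index in $\Gamma_L$. For a torsion free subgroup it is a statement about the ordinary Chow groups of a smooth variety.

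\section{Integral models.}

We now carry theorem 4.5 over to the models over $\Q$ and over $\Z$. The geometry that we need is all in [H-M].

Let $n\ge1$. Let $\Sigma$ be a finite set of primes containing every $p$ with $p^2$ dividing $|D_L|$, and containing 2 unless $L$ is hyperspecial at 2. Then the Shimura stack of the group $GSpin(L)$ has a regular model $\cM$ over $\Z[\Sigma^{-1}]$, with a tautological bundle $\cL$ of class $\lambda$. Tuples of special quasi-endomorphisms define stacks $\cZ(T,\mu)$, finite and unramified over $\cM$, which depend only on the $GL_g(\Z)$-orbit of $(T,\mu)$. We use the following results, of which (A) and (B) are in [H-M, section 2] and [H-MP, section 6], and (C) is in [H-M, section 3].
\begin{itemize}
\item[(A)] The product over $\cM$ of the stacks $\cZ(t_i,\mu_i)$ is the disjoint union of the $\cZ(T,\mu)$ for which $T$ has diagonal $(t_i)$. For $t>0$, $\cZ(t,\mu)$ is \'etale locally a disjoint union of Cartier divisors, and deformation theory identifies its normal bundle with $\cL^{-1}$. The stack $\cZ(0,\mu)$ is $\cM$ if $\mu=0$ and is empty otherwise.
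\item[(B)] If $K$ is positive definite and $L\oplus K$ satisfies the same conditions, there is a finite map $j$ from $\cM$ to the model for $L\oplus K$, compatible with $\cL$. The inverse image of $\cZ(T,(\mu,\nu))$ is the disjoint union of the $\cZ(T-Q(y),\mu)$ for $y\in\nu+K^g$.
\item[(C)] Suppose $L$ is a primitive sublattice of an even unimodular lattice of signature $(n+r,2)$, and $3\rk T\le n-2r-4$. Then $\cZ(T,\mu)$ is flat over $\Z[\Sigma^{-1}]$ and has pure codimension $\rk T$. It has a finite stratification by integral flat substacks $\cW_i$ of the same dimension, with integral fibers, such that each $\cW_1\cup\dots\cup\cW_i$ is closed.
\end{itemize}
The strata in (C) are the connected components of the loci where the lattice of given special endomorphisms, viewed in the unimodular case, has a fixed saturation.

All these stacks are quotients of quasi-projective schemes by general linear groups. So they have integral Chow groups, with refined Gysin maps for local complete intersection morphisms ([E-G], [Fu, 6.6 and 20.1]). For $t>0$ let $i^!_{t,\mu}$ be the Gysin map of $\cZ(t,\mu)\to\cM$. Let $i^!_{0,0}$ be multiplication by $-\lambda$, and let $i^!_{0,\mu}=0$ for $\mu\ne0$. We define $z(T,\mu)$ to be the part of
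$$i^!_{t_1,\mu_1}\cdots i^!_{t_g,\mu_g}[\cM]$$
that lies on $\cZ(T,\mu)$, and we define $Z(T,\mu)\in\CH^g(\cM)$ to be its direct image. On the generic fiber this is Kudla's class, by the excess intersection formula.

\begin{lemma}
Under the hypothesis of (C), the map from the integral group $\CH^1(\cZ(T,\mu))$ to $\Pic(\cZ(T,\mu)_\C)$ is injective.
\end{lemma}

\pf The kernel of restriction to the generic fiber is generated by the vertical prime divisors. Such a divisor $V$ is the closure of the fiber of some $\cW_i$ at some $p$. The divisor of $p$ on the closure of $\cW_i$ is $V$, with multiplicity 1, plus vertical divisors belonging to earlier strata. So $V$ is rationally equivalent to zero, by induction on $i$.

The generic fiber is smooth, and its complex components are orthogonal modular varieties of dimension at least 4. By the Koecher principle its ring of functions is finite \'etale over $\Q$. If a line bundle on it becomes trivial over $\C$, its sections form a free module of rank 1 over this ring, and a generator trivializes it. This proves lemma 5.1.

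\begin{theorem}
For every $g\ge1$, the series $\sum Z(T,\mu)q^Te_\mu$ is a Siegel modular form of weight $1+n/2$ and type $\rho_L$ with coefficients in the integral Chow group $\CH^g(\cM)$. The same holds on the canonical model over $\Q$, for every $L$.
\end{theorem}

\pf The second statement follows from the first by choosing $\Sigma$ and restricting to the generic fiber.

Suppose first that $e(L)\ge2g+4$ and $3g\le n-2r-4$. We claim that
$$z(T,\mu)=(-\lambda)^{g-\rk T}[\cZ(T,\mu)].\eqno(5.1)$$
Let $S$ be the index of $T$ and put $\mu'=(\mu_2,\dots,\mu_g)$. By induction it is enough to compute the part of $i^!_{t_1,\mu_1}[\cZ(S,\mu')]$ on $\cZ(T,\mu)$. It has codimension 0 there if $\rk T>\rk S$, and codimension 1 otherwise. By flatness in the first case, and lemma 5.1 in the second, it is determined by its restriction to the complex fiber. This restriction is the fundamental class in the first case and $-\lambda$ in the second, which proves (5.1). Condition (i) follows, as does the description of the singular coefficients used in lemma 4.4.

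For (ii), push the parts of the classes $i^!_{t_1,\mu_1}[\cZ(S,\mu')]$ forward to $\cZ(S,\mu')$ and form their generating series. It has coefficients in $\CH^1(\cZ(S,\mu'))$. On each component of the complex fiber it is the pullback of a series (4.1), for some lattice in the genus of $L$. So by the proof of lemma 4.3, lemma 5.1 and (2.2), it lies in $J_S(L)\otimes\CH^1(\cZ(S,\mu'))$. Multiplying by $(-\lambda)^{g-1-\rk S}$, pushing forward to $\cM$ and summing over $\mu'$ gives (ii). The proof of lemma 4.4 now applies unchanged, and theorem 3.7 gives the result in this case.

In general let $K=A_{\ell-1}$, where $\ell$ is a large prime not dividing $2|D_L|$. Then $L\oplus K$ satisfies the conditions on $\Sigma$. Its discriminant group has a bounded number of generators, so by [N] we can take $r$ bounded independently of $\ell$. The first case therefore applies to $L\oplus K$. The map $j$ of (B) is a local complete intersection morphism, as both models are regular, and $j^!$ commutes with the Gysin maps and with direct images. By (A), (B) and the excess intersection formula, on stacks over $\cM$ the operation $i^!_{t,(\mu,\nu)}$ is the sum of the operations $i^!_{t-Q(y),\mu}$ for $y\in\nu+K$. So lemma 4.1 holds for $j$. Lemma 2.1 and (2.1) then prove theorem 5.2, just as they proved theorem 4.5.

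\medskip
The rational classes of [H-M] also satisfy (5.1) for large lattices, and the pullback formula for unimodular $K$. These two properties determine them, so they are the images of our classes in $\CH^g(\cM)\otimes\Q$.

\section{Examples.}

The first two examples show what kind of torsion can occur. In both of them all the classes vanish after tensoring with $\Q$. We use the fact that the integral Chow ring of the complex stack $\cA_1$ is $\Z[\omega]/(12\omega)$ [E-G].

\medskip
\noindent{\bf Example 6.1.} Let $L=II_{2,2}$, so that $\D$ is a product of two upper half planes. Map $\cA_1$ to $X_L$ by $\tau\mapsto(\tau,\tau_0)$, where $\tau_0$ is not a CM point. Then $\lambda$ pulls back to $\omega$. The curve misses the special points, and each Heegner divisor pulls back to the divisor of the square of a modular polynomial in $j(\tau)$ and $j(\tau_0)$. So $\Theta_L$ pulls back to the constant series $(-\omega)^g$, which has order 12.

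Theorem 4.5 therefore says that 1 is a Siegel modular form of weight 2 and level 1 modulo 12. This is correct: it is the Hasse invariant modulo 3, and the square of any local lift of the Hasse invariant modulo 4. No classical form of weight 2 and level 1 has a nonzero constant term. So for every $g$ the series $\Theta_L$ fails to be a linear combination of classical forms with integer coefficients, and forms in the sense of Katz are unavoidable.

\medskip
\noindent{\bf Example 6.2.} Let $L=II_{1,1}\oplus\langle-2\rangle$, which is the case of level 1 in [G-K-Z]. On $\cA_1$ we have $\lambda=2\omega$, and the Heegner divisor of discriminant $-d$ has class $24H(d)\omega$, where $H(d)$ is the Hurwitz class number. So $\Theta_L$ pulls back to $\omega$ times
$$\sum_{d\ge0}24H(d)q^{d/4}e_{d\bmod2},\qquad H(0)=-1/12.$$
Over $\C$ this series is only the holomorphic part of Zagier's Eisenstein series. Theorem 4.5 says that modulo 12 it is a modular form of weight $3/2$.

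\medskip
\noindent{\bf Example 6.3.} Let $L=II_{18,2}\oplus\langle2m\rangle$. A family of K3 surfaces with a primitive quasi-polarization of degree $2m$ over a smooth complex variety $B$ has a period map to $X_L$. The special cycles pull back to the Noether-Lefschetz classes of the family. So these classes are the coefficients of a Siegel modular form of weight $21/2$ with values in $\CH^g(B)$ itself, and they generate a finitely generated subgroup of it.

\section*{References.}
\begin{itemize}\setlength{\itemsep}{0pt}
\item[{[A]}] H. Aoki, Estimating Siegel modular forms of genus 2 using Jacobi forms, J. Math. Kyoto Univ. 40 (2000).
\item[{[B98]}] R. E. Borcherds, Automorphic forms with singularities on Grassmannians, Invent. Math. 132 (1998).
\item[{[B]}] R. E. Borcherds, The Gross-Kohnen-Zagier theorem in higher dimensions, Duke Math. J. 97 (1999), 219--233.
\item[{[Bo]}] G. Boxer, Torsion in the coherent cohomology of Shimura varieties and Galois representations, thesis, Harvard, 2015, arXiv:1507.05922.
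\item[{[Br]}] J. H. Bruinier, Vector valued formal Fourier-Jacobi series, Proc. Amer. Math. Soc. 143 (2015).
\item[{[B-R]}] J. H. Bruinier, M. Westerholt-Raum, Kudla's modularity conjecture and formal Fourier-Jacobi series, Forum Math. Pi 3 (2015); correction, arXiv:2510.05031.
\item[{[B-R24]}] J. H. Bruinier, M. Raum, Formal Siegel modular forms for arithmetic subgroups, arXiv:2402.06572.
\item[{[E-G]}] D. Edidin, W. Graham, Equivariant intersection theory, Invent. Math. 131 (1998).
\item[{[F-C]}] G. Faltings, C.-L. Chai, Degeneration of abelian varieties, Springer, 1990.
\item[{[Fa]}] H. Fan, On the cohomological dimension of Siegel modular varieties and the modularity of formal Siegel modular forms, arXiv:2511.00799.
\item[{[Fl]}] M. Flores, Modularity of formal Fourier-Jacobi series from a cohomological point of view, arXiv:2411.12691.
\item[{[Fu]}] W. Fulton, Intersection theory, second edition, Springer, 1998.
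\item[{[G-K]}] W. Goldring, J.-S. Koskivirta, Strata Hasse invariants, Hecke algebras and Galois representations, Invent. Math. 217 (2019).
\item[{[G-H-S]}] V. Gritsenko, K. Hulek, G. K. Sankaran, Abelianisation of orthogonal groups and the fundamental group of modular varieties, J. Algebra 322 (2009).
\item[{[G-K-Z]}] B. Gross, W. Kohnen, D. Zagier, Heegner points and derivatives of $L$-series II, Math. Ann. 278 (1987).
\item[{[H-S]}] R. Hartshorne, R. Speiser, Local cohomological dimension in characteristic $p$, Ann. of Math. 105 (1977).
\item[{[H-M]}] B. Howard, K. Madapusi, Kudla's modularity conjecture on integral models of orthogonal Shimura varieties, arXiv:2211.05108.
\item[{[H-MP]}] B. Howard, K. Madapusi Pera, Arithmetic of Borcherds products, Ast\'erisque 421 (2020).
\item[{[Ka]}] N. M. Katz, $p$-adic properties of modular schemes and modular forms, Lecture Notes in Math. 350, Springer, 1973.
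\item[{[Ku]}] S. S. Kudla, Special cycles and derivatives of Eisenstein series, in Heegner points and Rankin $L$-series, MSRI Publ. 49, 2004.
\item[{[K-M]}] S. S. Kudla, J. J. Millson, Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables, Publ. Math. IH\'ES 71 (1990).
\item[{[McG]}] W. J. McGraw, The rationality of vector valued modular forms associated with the Weil representation, Math. Ann. 326 (2003).
\item[{[N]}] V. V. Nikulin, Integral symmetric bilinear forms and some of their applications, Math. USSR Izv. 14 (1980).
\item[{[O]}] F. Oort, A stratification of a moduli space of abelian varieties, Progr. Math. 195, Birkh\"auser, 2001, 345--416.
\item[{[P]}] A. Pollack, Automatic convergence for holomorphic modular forms, arXiv:2603.00838.
\item[{[R]}] M. Westerholt-Raum, Formal Fourier Jacobi expansions and special cycles of codimension two, Compos. Math. 151 (2015).
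\item[{[R26]}] M. Raum, The geometric unitary Kudla conjecture, arXiv:2603.04282.
\item[{[Y-Z-Z]}] X. Yuan, S.-W. Zhang, W. Zhang, The Gross-Kohnen-Zagier theorem over totally real fields, Compos. Math. 145 (2009).
\item[{[Z]}] W. Zhang, Modularity of generating functions of special cycles on Shimura varieties, thesis, Columbia, 2009.
\end{itemize}

\end{document}
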